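\documentclass[letterpaper,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\e}{\emph}
\newcommand{\Sg}{\Sigma}
\newcommand{\D}{\Delta}
\newcommand{\bd}{\mathsf{bd}}
\newcommand{\poly}{\mathsf{poly}}

\begin{document}
\title{Nearly Single-Exponential Bounds for Disjoint Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $k$ vertex-disjoint paths with prescribed ends in an arbitrary $n$-vertex graph can be found, or shown not to exist, in time $2^{k^{O(\log k)}}n^{O(1)}$. The best previous dependence on $k$ was doubly exponential.

The main combinatorial step concerns graphs on a surface with vortices of depth $d$. We show that every linkage can be rerouted so that, for a given surface and number of terminals, only $d^{O(\log d)}$ of its segments stray far from the vortices. A polynomial bound in one elementary rerouting statement would improve the running time to $2^{k^{O(1)}}n^{O(1)}$.
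\end{abstract}
\maketitle

\section{Introduction}
The algorithmic side of graph minor theory rests on the following theorem of Robertson and Seymour~\cite{gm13}.

\begin{theorem}
For some function $f$, one can decide in time $f(k)n^3$ whether $k$ given pairs of vertices in an $n$-vertex graph can be joined by vertex-disjoint paths.
\end{theorem}

For a long time no explicit $f$ was known. Geelen, Huynh and Richter~\cite{ghr} supplied the missing bound, for redundant vertices on surfaces, and Mazoit~\cite{mazoit} reduced it to a single exponential. More recently, Gorsky, Seweryn and Wiederrecht~\cite{gsw} proved the graph minor structure theorem with polynomial bounds, and Cavallaro, Gorsky, Kreutzer, Thilikos and Wiederrecht~\cite{cgktw} obtained $f(k)=2^{2^{\poly(k)}}$.

The usual method can go no further. It deletes redundant vertices and then spends time exponential in the treewidth, and a graph without redundant vertices can have treewidth $2^{\Omega(k)}$~\cite{ak}. This barrier has been passed for planar graphs~\cite{lmpsz,coo,wz} and for graphs on surfaces~\cite{cow}. Doing so in general is one of the central goals of the programme to make graph minors efficient~\cite{lsz}. Our first main theorem passes it for all graphs.

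\begin{theorem}\label{main}
There is a deterministic algorithm which, given an $n$-vertex graph and $k$ pairs of vertices, finds vertex-disjoint paths joining the pairs or reports that there are none, in time $2^{k^{O(\log k)}}n^{O(1)}$.
\end{theorem}

The same bound for edge-disjoint paths follows by passing to line graphs. We do not reach $2^{\poly(k)}$. The only superpolynomial loss in the exponent occurs in Theorem~\ref{comb}.

The second theorem needs some terminology. As in~\cite{ghr}, a \e{pattern} $\Pi$ is a family of disjoint vertex sets of size 1 or 2, and a \e{$\Pi$-linkage} is a family of disjoint paths having these sets as their ends. The \e{table} of a graph on a set $Z$ of \e{terminals} lists the patterns in $Z$ that have a linkage. If two edge-disjoint graphs share only terminals, then their tables determine the table of their union.

A graph $G$ with terminal set $Z$ is \e{$(g,d)$-embedded} if it is an edge-disjoint union $G_0\cup G_1\cup\dots\cup G_N$, where
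\begin{itemize}
\item $G_0$ is embedded in a surface $\Sg$, and the Euler genus of $\Sg$, its number of holes, and $|Z|$ sum to at most $g$;
\item $G_0$ meets $\bd(\Sg)$ exactly in vertices $v_1,\dots,v_N$, called \e{gates}, which have degree 1 in $G_0$ and are numbered hole by hole in cyclic order;
\item for $i\ge1$, the \e{piece} $G_i$ meets $G_0$ only in $v_i$, and the \e{adhesion set} $V(G_1\cup\dots\cup G_i)\cap V(G_{i+1}\cup\dots\cup G_N)$ has size at most $d$.
\end{itemize}
The pieces form the vortices. A vertex lying in every piece is an \e{apex}.

A curve is \e{normal} if it meets the embedded graph only in vertices. The \e{level} of a face is the least number of vertices on a normal curve from it to $\bd(\Sg)$. The level of a point is the greatest level of a face whose closure contains it, and the \e{height} of a set is the greatest level of its points. The \e{segments} of a linkage $L$ are the components of $L\cap G_0$.

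\begin{theorem}\label{tall}
There is a function $r=r(d)=d^{O(\log d)}$ with the following property. If a $(g,d)$-embedded graph has a $\Pi$-linkage for a pattern $\Pi$ in its terminals, then it has one in which only $O(gr)$ segments have height greater than $r$.
\end{theorem}

Those few segments may still wind around the surface exponentially often. We handle them with group-valued labellings, in the manner of Schrijver~\cite{schrijver}. Our treatment of long cylinders follows~\cite{wz}, and the shortcutting in Section~\ref{sectall} descends from the `hills' of~\cite{ghr}.

Section~\ref{seccomb} proves the rerouting statement, and Section~\ref{sectall} deduces Theorem~\ref{tall}. Section~\ref{secmain} derives Theorem~\ref{main} from a version for $(g,d)$-embedded graphs, which is proved in Sections~\ref{secsolve} and~\ref{secoptions}. Throughout, $d$ is at least a large constant.

\section{Rerouting Combs}\label{seccomb}
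A \e{comb} of length $m$ is a rectangle crossed by $m$ vertical \e{strands}, together with a set of \e{arcs}.
\begin{itemize}
\item The ends of the strands are the \e{points}. Each point is an end of exactly one arc.
\item A \e{top arc} joins two top points, or joins a top point to $-\infty$ or $+\infty$. \e{Bottom arcs} are similar. Arcs lie outside the rectangle and pass one another freely.
\item The strands and arcs form no cycle. They therefore form paths which pair up the infinite arcs.
\end{itemize}
The comb has \e{width} at most $d$ if at most $d$ top arcs and at most $d$ bottom arcs pass over each gap between or beside the strands. A \e{rerouting} is a set of disjoint curves in the rectangle which, together with the arcs, pairs the infinite arcs in the same way and leaves some point unused.

\begin{theorem}\label{comb}
There is a function $m(d)=d^{O(\log d)}$ such that every comb of width at most $d$ and length at least $m(d)$ has a rerouting.
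\end{theorem}

We shall replace strands by horizontal \e{wires}, numbered from the top. Take $j$ top arcs over a common gap. Lead wires $1,\dots,j$ up to their left ends, and lead their right ends down to become the new wires $1,\dots,j$. This \e{lift} permutes $[j]$. It moves $j$ exactly when the last of the arcs to start is not the first to end.

\begin{lemma}\label{sort}
Suppose that each of $s^2$ successive steps offers the identity and, for every $2\le j\le s$, some permutation of $[j]$ that moves $j$. Then every permutation of $[s]$ is obtained by a suitable choice at each step.
\end{lemma}
\begin{proof}
The permutations offered at one step generate a transitive group on $[s]$. So the set of positions that a given element can reach grows at each step until it is $[s]$. Bring the right element to position $s$ in $s$ steps, and continue by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{comb}]
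If an arc joins two consecutive points, replace their strands by a curve joining the two opposite points. So assume that no arc does. A \e{top peak} is a gap with the start of a top arc just to its left and the end of one just to its right. These two arcs differ, so every lift of $j$ arcs over the peak that includes both of them moves $j$. All statements about the top apply equally to the bottom.

At least $(m-d)/2$ gaps are followed by the start of a top arc. Among them, choose a largest family having the same number of top arcs over them and the same number of bottom arcs. Call these gaps \e{good}. For an interval $I$ between good gaps, let $p(I)$ and $q(I)$ count the top and bottom arcs over a good gap of $I$ that do not span $I$.

Put $\eta=1/200$. Divide the current interval into $d^{34}$ \e{blocks} with nearly equal numbers of good gaps. If in some block $p$ or $q$ falls below $1-\eta$ times its current value, pass to that block and repeat. This happens $O(\log d)$ times. For suitable $m(d)$, we end with an interval $I$ whose blocks each have at least $100d^2$ good gaps.

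Ignore the arcs spanning $I$, and write $p=p(I)$ and $q=q(I)$. Each good gap of $I$ has $p$ top arcs over it, and each block is spanned by at most $\eta p$ top arcs. The same holds at the bottom with $q$.

At most $4d$ arcs leave a block. So each block has a good gap, its \e{site}, such that the arcs at the nearest $d+1$ strands on either side stay in the block. Moving from the site in a direction in which the number of arcs increases, we find a top peak and a bottom peak. The arcs over each peak are those over the site, together with arcs inside the block. At the top there is at least one such extra arc.

\begin{claim}\label{collar}
Take a thin rectangle, called a \e{collar}, along the top of at least $d^4$ consecutive blocks. Let $S$ be a set of at most $p/2$ points of its boundary. Every pairing of $S$ can be realized by disjoint curves in the collar and arcs lying within these blocks.
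\end{claim}
\begin{proof}[Subproof]
Some $3d^2$ consecutive blocks have no point of $S$ on their top side. Lead $S$ to wires entering this run from the left. Over the top peak of any block, at least $p-2\eta p$ arcs stay within the block and its two neighbours. Apply Lemma~\ref{sort} at every third block to make partners adjacent, and join them.
\end{proof}

The \e{zone} of a block is its union with its two neighbours. An arc over the site is \e{far} if it spans the zone, and \e{near} otherwise. We measure lengths in blocks, treating arcs that leave $I$ as infinitely long.

\begin{claim}
There are $4d+4$ successive \e{groups} of $d^4$ blocks, called \e{stations}, such that
\begin{itemize}
\item all stations have the same numbers $p'$ and $q'$ of near top and bottom arcs;
\item stations are at least $3d^4$ apart, and no arc longer than $d^4$ has an end in the zone of a station;
\item groups are at least $3d^{22}$ apart, and no arc longer than $d^{22}$ has an end in the interval spanned by the zones of a group.
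\end{itemize}
\end{claim}
\begin{proof}[Subproof]
For $\ell\le d^{22}$, the ends of arcs longer than $\ell$ have density $O(d/\ell)$ per block. Start with the most frequent pair $(p',q')$, discard the blocks whose zones contain an end of an arc longer than $d^4$, and space out the rest. The remaining density is at least $d^{-7}$. Now divide $I$ into windows of $d^{12}$ blocks. A fraction at least $d^{-8}$ of them contain $d^4$ remaining blocks. Only a fraction $O(d^{-9})$ contain or adjoin an end of an arc longer than $d^{22}$. Discard these and space out the others.
\end{proof}

A \e{cell} is the interval from the first site of one group to the last site of a later group. Its \e{ports} are the points in it whose arcs leave it. Such an arc passes over one of the two bounding sites. The port is \e{special} if the arc is far there. Otherwise it is a \e{left} or \e{right} port, according to the site.

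\begin{claim}\label{cell}
A matching of ports can be realized by disjoint curves and arcs inside the cell, leaving a point unused, if either
\begin{itemize}
\item[(i)] no two special ports are matched, or
\item[(ii)] at most $10\eta(p+q)$ left ports are matched to right ports.
\end{itemize}
\end{claim}
\begin{proof}[Subproof]
Lead the left ports to $p'+q'$ wires. Each later station of the left group offers lifts of up to $p'+1$ wires at the top and up to $q'$ wires at the bottom, without using far arcs. These two ranges overlap or one covers all the wires. Hence any permutation of the wires is a product of $O(d)$ permutations of the two ranges. By Lemma~\ref{sort}, we can arrange the wires in any order.

Between the zones of two consecutive stations, equally many of their far top arcs end and start. Join these in pairs by Claim~\ref{collar}. The curves of the lifts that cross this collar lead to arcs spanning a block next to one of the two stations. There are at most $2\eta p$ such curves, and we include them in the pairing, for a total of at most $6\eta p$ points. Do the same at the bottom, and symmetrically in the right group.

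Every special port is now joined to a point between the two groups, on its own side. The left and right ports arrive there as wires, in any order we like.

In case (i), put the partners of the top special ports uppermost and those of the bottom special ports lowermost. Order the other wires so that they can be joined without crossings. Then join the special ports to their partners in the two collars between the groups. At the top this involves at most $8\eta p$ points, including the curves of the adjacent lifts.

In case (ii), suppose that $p\ge q$. Join the left--left and right--right pairs directly. Use the bottom collar to bring the bottom special ports to the centre of the cell, and lead everything that remains to the top collar. This involves at most $52\eta p\le p/2$ points.

In both cases only $O(d)$ points of a station are used, so some point is unused.
\end{proof}

Consider the cell from the first group to the last. Its strands and internal arcs form at most $p+q\le 2d$ paths. By Claim~\ref{cell}(ii), we may assume that more than $10\eta(p+q)$ of them join a left port to a right port. Call these \e{through paths}.

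The other groups bound $2d+1$ disjoint cells. While some path visits exactly one remaining cell, discard that cell. Each path causes this at most once, so some cell remains.

Regard the remaining cells as boxes in which ports may be matched arbitrarily. Choose the matchings so that the paths keep their ends and no path visits exactly one box. Subject to this, match as few special ports to each other as possible. Cycles may be dropped.

Suppose that a path $P$ uses a pair of special ports in a box $A$. It also uses a pair in another box $A'$. There are at most $4\eta(p+q)$ far arcs at the ends of $A$ and $A'$, so some through path $P'$ avoids them all. It must then use a pair of non-special ports in each of the two boxes. Cut $P$ and $P'$ at these four pairs and exchange their middle parts. Both paths still visit both boxes, and each new pair contains a non-special port. This contradicts our choice.

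So Claim~\ref{cell}(i) applies in every box, and we have a rerouting.
\end{proof}

We expect that the repeated passage to a block can be avoided.

\begin{conjecture}
Theorem~\ref{comb} holds with $m(d)=d^{O(1)}$.
\end{conjecture}

By the rest of this paper, the conjecture implies Theorem~\ref{main} with running time $2^{\poly(k)}n^{O(1)}$.

\section{Bounding Tall Segments}\label{sectall}
We use the following theorem of Robertson and Seymour~\cite{gm6}.

\begin{theorem}\label{disk}
Let a graph be embedded in a disk, and let $\Pi$ be a pattern on the boundary in which no two pairs cross. Suppose that every normal curve between boundary points contains at least as many vertices as the number of members of $\Pi$ that it meets or separates. Then there is a $\Pi$-linkage.
\end{theorem}

We also use a standard fact. Suppose that disjoint paths cross a family of disjoint nested paths or concentric cycles, from the first member to the last, using as few edges outside the family as possible. Then they are \e{orthogonal} to the family: each meets each member in a single subpath.

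\begin{proof}[Proof of Theorem~\ref{tall}]
Let $\Sg_j$ be the set of points of level at least $j$. For $j\ge1$, the boundaries $\bd(\Sg_j)$ are pairwise disjoint subgraphs of $G_0$. Let $H$ be their union. Choose a $\Pi$-linkage $L$ with as few edges outside $H$ as possible. Then
\begin{equation}\label{minimal}
\text{every $\Pi$-linkage in $L\cup H$ uses every edge of $E(L)\setminus E(H)$.}
\end{equation}
These edges include the edges of $L\cap G_0$ at gates.

\e{Mark} the first gate of each hole, each terminal in $G_0$, and, for each other terminal, the gate of one piece containing it. A \e{link} is a component of the part of $L$ in the pieces. We view it as an edge between two gates, using the marked gate if it ends at a terminal. At most $d$ links pass over any position in the order of the gates.

A \e{bump} is a segment $P$ that cuts off a closed disk $\D(P)$ without marks. Its \e{base} is $\D(P)\cap\bd(\Sg)$. Segments are \e{parallel} if they run side by side across a disk without marks, between two intervals of $\bd(\Sg)$, with only bumps based on a single one of these intervals between them.

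In the next two claims, $\Gamma_j$ denotes either $\Sg_j$ for all $j$, or the component of $\Sg_j$ containing a fixed vertex for all $j$. A set has \e{$\Gamma$-height} at most $i$ if it avoids $\Gamma_{i+1}$.

\begin{claim}\label{hill}
Suppose that $L$ meets a disk in exactly $t$ segments, all joining two opposite sides. Suppose that the rest of the boundary of the disk, and some curve in it joining those sides, have $\Gamma$-height at most $i$. Then the segments have $\Gamma$-height at most $i+t$.
\end{claim}
\begin{proof}[Subproof]
Restrict $L\cup H$ to the disk and delete the vertices in $\Gamma_{i+t+1}$. Consider a normal curve for this graph that separates the two sets of ends. It meets the given curve. If it reaches $\Gamma_{i+t}$, then it meets the $t$ boundaries $\bd(\Gamma_{i+1}),\dots,\bd(\Gamma_{i+t})$. Otherwise it meets all $t$ segments in undeleted vertices. By Menger's theorem and planarity, the segments can be rerouted in this graph. Now apply \eqref{minimal}.
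\end{proof}

In particular, the $\Gamma$-height of a bump exceeds the greatest $\Gamma$-height of a bump inside it by at most one. Put $m=m(d)$.

\begin{claim}\label{strip}
If the bumps between $m$ parallel segments have $\Gamma$-height at most $i$, then the segments have $\Gamma$-height at most $i+2m$.
\end{claim}
\begin{proof}[Subproof]
Take the disk between the two extreme segments, and remove the disks of the intervening bumps. If some curve from its top to its bottom avoids $\Gamma_{i+m}$, apply Claim~\ref{hill}. Otherwise each of $\bd(\Gamma_{i+1}),\dots,\bd(\Gamma_{i+m})$ contains a path across the disk joining the extreme segments.

The segments are the strands of a comb of width at most $d$. Its arcs are formed by links and intervening bumps, and an arc is infinite if it leaves its interval. Theorem~\ref{comb} gives a rerouting, which has at most $m$ curves. A normal curve from top to bottom meets the $m$ paths just found. Any other normal curve cuts off points of one side only, and meets all their strands. So Theorem~\ref{disk} realizes the rerouting in $L\cup H$, contrary to \eqref{minimal}.
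\end{proof}

Fix a vertex on a bump, and let the $\Gamma_j$ be the components containing it. We will bound its level. Put $w=10d$, and call a bump \e{high} if it meets $\Gamma_w$. As $\Gamma_w$ is connected, a bump nested between two high bumps is high. Every high bump has \e{rank} at least 0, and it has rank at least $s+1$ if it encloses two bumps of rank at least $s$ with disjoint disks.

Inside a bump of rank $s$, the bumps of rank $s$ are nested. By induction and the two claims, a bump of rank $s$ has $\Gamma$-height at most $w+2m(s+1)$.

\begin{claim}\label{rank}
Every high bump has rank $O(d^3)$.
\end{claim}
\begin{proof}[Subproof]
Suppose not. We shall find a bump whose interior can be simulated by bumps well inside it. Let $\rho$ be a large multiple of $d$, and picture the base at the top, as in a comb.

\e{Idle paths.} A subpath of $L$ is \e{idle} for a bump $P$ if it passes from one side of the base of $P$ to the other, through links and bumps inside $P$, without meeting $\Gamma_1$. There are at most $d$ such paths, and their number does not decrease when we pass to a bump inside $P$. So there is a bump $P_0$, of rank $s\ge(d+2)\rho$, for which this number is the same as for every bump inside it of rank at least $s-(d+2)\rho$. Call these bumps \e{big}.

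Leave the idle paths of $P_0$ untouched. Let $G^*$ consist of the other bumps in $\D(P_0)$, the links between them, and the parts of $\bd(\Gamma_1),\dots,\bd(\Gamma_w)$ in $\D(P_0)$, which we call \e{rows}. Two properties follow.
\begin{itemize}
\item[(a)] A subpath of $L\cap G^*$ passing the base of a big bump meets a row. In particular, no single link passes over that base.
\item[(b)] Every component of a row meets $P_0$. Hence every big bump is joined to $P_0$ by $w$ disjoint paths in the rows.
\end{itemize}
For (b), note that $\Gamma_j$ is connected and meets $P_0$, while each component of its complement reaches $\bd(\Sg)$.

\e{Displays.} A \e{display} in a big bump $P$ is a family of at most $d$ disjoint paths of $G^*$ with ends on $P_0$, each of which stays in $\D(P)$ from its first link to its last. The initial and final portions are its \e{tails}.

A display defines a matching on a line, by the order of its ends on $P_0$. The \e{depth} of a matching is the greatest $j$ such that some $j$ of its arcs form a lift moving $j$, or 1 if there is no such lift. Dropping arcs from this lift gives a lift moving $j'$ for every $2\le j'\le j$.

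Let $\kappa(P)$ be the greatest depth of a display in $P$. It is monotone and at most $d$. So there is a bump $Q_1\ne P_0$ such that all bumps inside it whose rank is within $\rho$ of its own are big and have the same value $\kappa=\kappa(Q_1)$.

Put $t=3d$. Choose nested big bumps $Q_1,\dots,Q_{2t+w+1}$, going inwards, with a big bump between each two consecutive left feet and between each two consecutive right feet. Inside the last, choose bumps $P_1,\dots,P_{d^4}$ with $\kappa(P_i)=\kappa$, each wrapped in $w$ further bumps which enclose no other $P_{i'}$. All this costs only $O(d)$ in rank.

By (b), there are disjoint paths $T_1,\dots,T_w$ in the surface from $Q_{2t+w+1}$ to $P_0$, orthogonal to the $Q_i$. Number them from left to right.

\e{A small separation.} Let $G_\ell$ be the part of $G^*$ between $Q_1$ and $Q_{2t}$ that lies on or to the left of $T_{d+1}$, including the links between its gates. Delete from it the edges of rows that are attached to $Q_{t+1}$ from outside. The rightmost vertex of $Q_i$ in $G_\ell$ is an \e{outer port} if $i\le t$, and an \e{inner port} otherwise. The outside of $Q_{t+1}$ is joined to the rest of $G_\ell$ only by at most $d$ links, which we call \e{central}. Take a maximum family $F_\ell$ of disjoint paths from outer to inner ports, and a separator $Z_\ell$ of the same size.

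An \e{exit} is a vertex at which $L$ leaves $G_\ell$. By (a), it lies on $T_{d+1}$, or is a gate between $Q_1$ and $Q_2$, or a gate between $Q_{2t-1}$ and $Q_{2t}$. Consider a path of $G_\ell-Z_\ell$, outside $Q_{t+1}$, from an exit to a central link. We show that its component contains an outer port.

If the path starts on $T_{d+1}$, then it meets $T_1,\dots,T_{d+1}$. One of these avoids $Z_\ell$, and it meets some $Q_i$ with $i\le t$ that also avoids $Z_\ell$. Otherwise the path passes a closed region between consecutive $Q_i$ that contains no vertex of $Z_\ell$. By (a), it meets one of these two bumps or a row there. By (b), the row leads to the boundary of the region, and so to an outer port.

The same argument applies on the inner side. Hence no component of $G_\ell-Z_\ell$ contains both an outer exit or port and an inner one.

Define $F_r$ and $Z_r$ symmetrically on the right. Then $Z_\ell\cup Z_r$ splits $L$ into an inner part $L_{\rm in}$ and an outer part $L_{\rm out}$, the latter containing the idle paths. It also splits each path of $F_\ell\cup F_r$ into two halves. Away from the separator, the outer halves avoid $L_{\rm in}$ and the inner halves avoid $L_{\rm out}$. Keep only the paths of $F_\ell\cup F_r$ that pass through ends of $L_{\rm in}$.

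Ports can be led along the $Q_i$ to the middle paths $T_j$, and then out to $P_0$. So $F_\ell$ gives a display in $Q_1$, as does $F_r$, and as does $L_{\rm in}$ extended by the outer halves. Let $\mu$ be the matching of the last display. All three have depth at most $\kappa$. In particular, viewed as lifts, $F_\ell$ and $F_r$ permute only the top $\kappa$ wires.

\e{The simulation.} Discard $L_{\rm in}$. Lead the inner halves inwards along the middle $T_j$ to $Q_{2t+1}$, and view them as wires entering from the left and right. To restore $\Pi$, it suffices to realize on these wires first $F_\ell^{-1}$, then $\mu$, and then $F_r^{-1}$.

To realize $\mu$, sweep from left to right and keep its open arcs as the top wires, the newest lowest. If the arc that must end is not the newest, then at most $\kappa$ arcs are open, by the definition of depth. One permutation of the top $\kappa$ wires then brings it into position. So $O(d)$ permutations of the top $\kappa$ wires suffice in all. By Lemma~\ref{sort}, we obtain them by choosing at most one displayed lift in each $P_i$.

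It remains to draw the wires. Keep the chosen lifts without their tails. From $\D(Q_{2t+1})$ remove the disks of their bumps and of the bumps of the idle paths. In the resulting disk we must link a pattern without crossings, and any curve separates at most $w$ of its pairs. Consider a normal curve with fewer than $w$ vertices.
\begin{itemize}
\item If it ends on $Q_{2t+1}$, then it stays outside $Q_{2t+w+1}$. It cuts off only ends lying on $Q_{2t+1}$, and meets the corresponding paths $T_j$.
\item If it meets some $\D(P_i)$, then it stays inside the wrapping of $P_i$. It cuts off only gates of that lift, and meets their tails.
\item Otherwise, by (b), it cuts off no $P_i$, and so separates no pair.
\end{itemize}
Theorem~\ref{disk} therefore supplies the wires in $G^*$. The new linkage does not use the gates of $Q_{2t+w+1}$, contrary to \eqref{minimal}.
\end{proof}

It follows that every bump has height at most some $r_0=O(d^3m)$. By Euler's formula, the other segments fall into $O(g)$ parallel classes. Apply Claim~\ref{strip} with $\Gamma_j=\Sg_j$. In a class with at least $m$ members, every member has height at most $r:=r_0+2m$. So only $O(gm)$ segments are taller.
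\end{proof}

\section{Disjoint Paths in General Graphs}\label{secmain}
To account for edges from the apices to the surface, we equip a $(g,d)$-embedded graph with \e{options}. An option consists of
\begin{itemize}
\item a set of at most six edges of $G_0$, connected under the relation of being consecutive around a vertex, and
\item a \e{replacement graph}, which meets $G$ in $O(d)$ \e{attachments}. Each attachment is an apex, an end of one of these edges, or a vertex of a piece whose gate is such an end.
\end{itemize}
Different options have disjoint edge sets. To \e{exercise} an option is to delete its edges and add its replacement graph. The table now records, for each pattern, the least number of options that must be exercised to obtain a linkage, if this is at most $2d$. Pieces and replacement graphs are given by their tables on their $O(d)$ shared vertices and terminals.

\begin{theorem}\label{options}
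The table of a $(g,d)$-embedded graph with options can be computed in time $2^{\poly(g,r)}n^{O(1)}$, where $r=r(d)$ and $n$ is the size of the input.
\end{theorem}

We postpone the proof and first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
It suffices to decide existence, since the paths can then be found by deleting edges. We use two known algorithms.
\begin{itemize}
\item Given a $K_{5k+1}$ minor, one can find in polynomial time a vertex whose deletion does not change the answer~\cite[(6.1)]{gm13}.
\item In time $2^{\poly(t)}n^{O(1)}$, one can find either a $K_t$ minor or a tree-decomposition of adhesion $\poly(t)$ whose torsos are nearly embedded. The genus, the numbers of apices and vortices, and the width of the vortices are all $\poly(t)$~\cite{gsw}.
\end{itemize}
So we may assume that we have such a decomposition with all parameters $\poly(k)$. Treat the terminals as apices of every torso. Root the tree and split subtrees into components, so that the vertices strictly below each adhesion set induce a connected graph adjacent to all its non-terminal vertices. We compute tables from the leaves up. At each node, the adhesion set towards the parent is added to the apices.

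Apart from apices, each child attaches to a clique of the torso. We may assume, as usual (compare~\cite{dkmw}), that this clique lies in one bag of a vortex, or is a vertex, an edge, or a facial triangle of the surface. We recall why this keeps the parameters polynomial.

Consider triangles in the surface, and paths of length one or two between vortex vertices. If one does not cut off a disk, cut along it. Add its vertices, and the vortex bags at its ends, to the apices. This happens $\poly(k)$ times.Then take the maximal disks cut off, and solve them first in the same way. The inside of a triangle becomes a family of children. A disk along a vortex, together with its stretch of the vortex, becomes a single bag. Its boundary lies in two old bags and three vertices, so apices do not accumulate. A clique not contained in the enlarged vortices now has only surface edges, and has the required form.

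Subdivide the surface edges at vortex vertices to obtain gates. The vortex bags with their children become the pieces, and we add trivial pieces and pendant gates where needed.

Every other child becomes an option, after merging children with the same clique. Its edges are a private copy of the clique, or a dummy pendant edge if the clique is one vertex. A vortex vertex in the clique is represented by a private neighbour joined to it through a gate. Edges from the apices to the surface are treated like children.

A linkage uses at most $2d$ edges at apices. A child in which it uses none is equivalent to its clique, since the clique has at most three vertices. So Theorem~\ref{options}, with $g,d=\poly(k)$, computes the table of the node.
\end{proof}

\section{Disjoint Paths on Surfaces with Vortices}\label{secsolve}
We begin with some conventions for graphs of height at most $h$, where $h$ is at least a large constant.

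Join each terminal of $G_0$ by a pendant edge to a gate on a new hole. A component of $G_0$ that lies in a disk and has no gate interacts with the rest only through apices. We treat it separately, with a hole in its outer face. The remainder is made cellular by drawing $O(g)$ paths of length two, whose middle vertices are new terminals, required as singletons in the pattern. This increases $g$ and $h$ by $O(g)$.

The \e{radial graph} has the vertices and faces as its \e{nodes}, and an edge of length $1/2$ for each corner. A forest of shortest paths to the gates gives every node a \e{root path}. The usual tree--cotree construction cuts $\Sg$ into disks along $O(g)$ normal curves with $O(h)$ vertices each. We call this the \e{cut system}.

We use two facts about a tree without leaves. First, pairwise intersecting balls have a common point, their intersection is a ball, and taking neighbourhoods commutes with this intersection. Second, suppose that each of two subtrees lies within distance 1 of the other. If two vertices are at distance at most 1, then so are their respective projections to the subtrees.

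\begin{lemma}\label{solve}
The table of a $(g,d)$-embedded graph of height at most $h$, without options, can be computed in time $h^{\poly(g,r)}n^{O(1)}$.
\end{lemma}
\begin{proof}
Fix a pattern, and give each of its members a colour. It is enough to find vertex-disjoint subgraphs, one per colour, containing the appropriate terminals and having odd degree exactly at the prescribed pairs. Our algorithm accepts only if these exist.

Suppose that a linkage exists, and take one from Theorem~\ref{tall}. It has at most $K=O(gr)$ \e{tall} segments, of height greater than $r$. Extend any that end at terminals of $G_0$ to the new gates. The other segments are \e{short}. Increasing $r$ by one, we may assume that their vertices and incident faces are all \e{shallow}, meaning that their root paths have length at most $r+1/2$. The remaining nodes are \e{deep}.

Let $T$ be the Cayley tree of the free product of groups of order two, one for each colour (we use at least three). A family of coloured curves assigns a crossing word $\phi(\gamma)$ to each radial walk $\gamma$. A \e{labelling} $f$ maps nodes to points of $T$, and faces to vertices of $T$. It \e{violates} a walk $\gamma$ from $x$ to $y$ if the distance from $f(x)$ to $\phi(\gamma)f(y)$ exceeds the length of $\gamma$. It is \e{valid} if it violates no walk. Labels of vertices can always be taken to be vertices or midpoints of edges of $T$.

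Under a valid labelling, the labels around a vertex lie in a single edge of $T$. Give each edge of $G_0$ the colour by which the labels on its two sides differ, if they do. The colour classes are then vertex-disjoint, and have even degree except at gates. Conversely, if the curves are isotopic to the tall segments, then those segments arise from a valid labelling, which we call the \e{true} labelling.

\begin{claim}
We can list $h^{\poly(g,r)}$ choices of $\phi$, one of which has the following properties. Labelling every face by 1 is valid, the true labels of faces of level $j$ have length at most $4K+2j$, and boundary intervals without marks have words of length at most $4K$.
\end{claim}
\begin{proof}[Subproof]
Slide the ends of the tall segments along each hole to its first gate, and remove bigons with the cut system. There remain $O(gh+gK)$ crossings. The resulting curves are determined by their colours and by the numbers of chords between the $O(g)$ sides of the disks. Try every possibility. For the right one, the true labels at level 0 have length at most $2K$.

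We find some valid labelling with this property. Give each face of level 0 the ball of radius $2K$, and each other face all of $T$. Repeatedly intersect the set at a face with the 1-neighbourhood of the translated set at an adjacent face. Radii soon become at most $2K+h$, and then drop at every change, so this stops in polynomial time.

At the end, the centres at adjacent faces are within distance 1. Projecting the true labelling to the central vertices or edges therefore gives a valid labelling. With at most two choices per face, we can find one, say $f_0$, by 2-SAT. Now replace $\phi(\gamma)$ by $f_0(x)^{-1}\phi(\gamma)f_0(y)$ for walks between faces.
\end{proof}

Put $s=4K+2r$. We seek labels of length at most $s$ on the shallow faces. A \e{bridge} is a walk between shallow faces whose internal nodes are deep. It is \e{taut} if its length exceeds that of its reduced word by at most $2s$. Only taut bridges can be violated. A bridge is \e{long} if its length exceeds $3s$.

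Greedily choose a maximal family $\mathcal B$ of internally disjoint long taut bridges, always taking a shortest available one. A \e{region} is a component of the set of deep nodes not on these bridges.

\begin{claim}
The family $\mathcal B$ can be found within the stated time. Each member has $h^{\poly(g,r)}$ labellings that violate none of its edges and have end labels of length at most $s$. Each region is adjacent to $O(g)$ members.
\end{claim}
\begin{proof}[Subproof]
At most $s$ cancellations occur along a taut bridge. So a breadth-first search need only remember the current node, the number of cancellations, the last $s+1$ letters, and the length so far, truncated at $3s+1$. A shortest available bridge thus visits each node $g^{O(s)}$ times. This bounds its number of crossings with the cut system. Between crossings, its word has length $O(gh+gK)$. As it is taut, its length is at most $\poly(h)g^{O(s)}$.

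A labelling of the bridge traces a walk in $T$ in which all but $O(s)$ steps move towards the final label. It is determined by its ends and these steps.

Extend each member of $\mathcal B$ by root paths to the boundary. The extensions can be drawn disjointly, and they meet no region. No extended bridge lies in a disk attached along a boundary interval without marks, since its word would then have length at most $s$. So a neighbourhood of each contains an essential simple arc. These arcs fall into $O(g)$ parallel classes. Among any five in a class, no region touches both the second and the fourth bridge.
\end{proof}

Consider the following constraint problem. We choose
\begin{itemize}
\item labels of length $O(s)$ on all nodes of level at most $r+4s$, violating no radial edge between them, and of length at most $s$ on shallow faces;
\item a labelling of each member of $\mathcal B$, agreeing with these labels at its ends;
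\item colours for some edges between shallow vertices, representing the short segments; and
\item a coloured entry in the table of each piece.
\end{itemize}
Every shallow or shared vertex must see at most one colour, and must have the correct parity.

We also require that no walk from a node on a member of $\mathcal B$ to another such node, or to a shallow face, is violated if its interior lies in one region or is empty. This is enforced for each pair of labels by propagating balls through the region, as above, and rejecting if a set becomes empty. The true linkage satisfies all the constraints.

Conversely, take a solution. It violates no walk between shallow faces. Indeed, it suffices to check taut bridges. Those that are not long are explicitly labelled. A long one meets a member of $\mathcal B$, by maximality, and so splits into walks that have been checked.

For each face, intersect the balls imposed on it by all walks from shallow faces. These balls meet pairwise, so the intersection is nonempty. The sets for adjacent faces lie within distance 1 of each other. Projecting the constant labelling 1 onto them gives a valid labelling that extends the labels on shallow faces. Adding its colour classes to the short segments and pieces, modulo two, gives the required subgraphs.

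Finally, we solve the constraint problem. Store the labelling of each member of $\mathcal B$ at all its internal nodes and at all nodes of adjacent regions. Each node holds $O(g)$ such variables, and every constraint becomes local. Within each region and each bridge, contract the components lying above level $r+4s$.

The constraints now live on a graph in $\Sg$ whose vertices are all within distance $O(s)$ of the holes. Its treewidth is $O(g^2s)$, and a tree-decomposition can be found in polynomial time~\cite{eppstein}. Each vertex has $h^{\poly(g,r)}$ states, so dynamic programming finishes the proof.
\end{proof}

\section{Redundant Options}\label{secoptions}
By Lemma~\ref{solve}, we can afford to try all choices when there are few options. Call an option \e{redundant} if forbidding its exercise does not change the table. Our task is to find one when there are many.

Apply Theorem~\ref{tall} with the attachments of the exercised options as additional terminals. Deleting their edges changes levels by $O(d)$, which we absorb into $r$. Thus we may always assume that a linkage has at most $K=O((g+d)r)$ tall segments. We view the ends of segments inside $\Sg$ as punctures.

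A \e{test} consists of a part $D$ of the graph cut off by $O(g)$ curves, possibly after contracting edges, together with some terminals and \e{bands}. A band is a set of new edges matching two intervals of vertices on the curves, in the same or the opposite order. Each band increases the Euler genus by at most two.

A linkage \e{fits} the test if the new edges represent subpaths of it outside $D$, and the rest of its outside part meets $D$ only in terminals. Its part in the test can then be replaced by any linkage of the test with the same pattern.

Suppose that every choice of exercised options that realizes a pattern does so with a linkage fitting one of a list of tests. For each test and each pattern in it, keep a smallest set of options that works. An option that is available in all the tests and is never kept is redundant. We produce such lists with the following observation.

\begin{lemma}\label{bands}
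Suppose that the vertices used by a linkage on the boundary of $D$ consist of $c$ intervals and $c$ other vertices. Suppose that tall segments cross at every vertex of the intervals, and that no subpath outside $D$ with both ends in one interval is homotopic into that interval. Then the linkage fits a test with $O(g+d+c+K)$ bands and terminals.
\end{lemma}
\begin{proof}
Follow the linkage outwards from each vertex of the intervals. All but $O(c+K)$ of these subpaths return to an interval without leaving the surface. Those that return are disjoint and essential, relative to the punctures, the holes and the ends of the intervals. By Euler's formula they form $O(g+d+c+K)$ parallel classes, and each class is a band.
\end{proof}

\begin{lemma}\label{bounded}
The table of a $(g,d)$-embedded graph of height at most $h$, with options, can be computed in time $h^{\poly(g,r)}n^{O(1)}$.
\end{lemma}
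\begin{proof}
The radial graph divides $\Sg$ into \e{tiles}, each containing at most one edge of $G_0$. Two tiles are adjacent if they share a radial edge outside the forest of root paths. This adjacency graph has degree at most 4 and cycle rank $O(g)$. Assign each option to one of its tiles. The \e{weight} of a set of tiles is the number of options assigned to it.

A \e{pocket} is a set of tiles that induces a tree and is joined to the rest by one or two edges. It forms a disk whose boundary consists of those edges and one or two \e{sides}, which run along the forest and $\bd(\Sg)$. A node occurring twice on this boundary is regarded as two nodes. The boundary has $O(h)$ deep nodes.

Put $\Lambda=h^3$, and let $P'\subset P$ be pockets. A \e{crossing walk} is a walk on deep nodes from $\bd(P)$ to $\bd(P')$, lying between them. Its \e{$p$-length} is its length plus $p$ times its winding number around $P'$. We measure winding by crossings with a fixed arc running along a root path and the boundary.

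Call the pair $(P,P')$ \e{confluent} if the following holds for every integer $p$ with $|p|\le\Lambda$. Among any three crossing walks of length at most $\Lambda$, some two can be replaced by crossing walks with their last nodes exchanged, without increasing the total $p$-length. In particular, the boundaries of a confluent pair share at most two deep nodes.

The next argument is related to the bounds on distance patterns in planar graphs in~\cite{cev,lp}.

\begin{claim}\label{confluent}
There is $B=h^{O(1)}$ such that among any $B$ disjoint pockets in $P$, one is confluent with $P$.
\end{claim}
\begin{proof}[Subproof]
Otherwise, choose for each pocket a witnessing $p$ and three walks. Record $p$, their first nodes and their $p$-lengths. Also record, for each first node and each last node, the least $p$-length of a crossing walk of length at most $2\Lambda$ between them. Here all winding arcs end at the same point of $\bd(P)$.

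There are $h^{O(1)}$ possible records, and each walk enters $O(\Lambda)$ pockets. So two pockets $P_1,P_2$ have the same record, and their walks avoid each other's interiors.

Let $\omega_1$ and $\omega_2$ be the two winding numbers. The cyclic cover of $P\setminus(P_1\cup P_2)$ defined by $\omega_1-\omega_2$ is planar. The curve $\bd(P)$ lifts to it, and the preimage of each $\bd(P_i)$ is connected. Lift the six walks from one lift of $\bd(P)$. As $K_{3,3}$ is not planar, two lifts with different first nodes meet.

Exchange their initial parts. These parts have the same value of $\omega_1-\omega_2$, so the total $p$-length is unchanged. Since the records agree, this contradicts the choice of the witnesses.
\end{proof}

\begin{claim}\label{sequence}
If there are at least $gRB^{O(\ell^2)}$ options, then we can find pockets $P_0\supset\dots\supset P_\ell$ such that consecutive pairs are confluent, $P_\ell$ has weight at least $R$, and $P_0$ has weight at most $RB^{O(\ell^2)}$.
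\end{claim}
\begin{proof}[Subproof]
Put $R_i=R(10B)^{i(\ell+2)}$. Suppose that, for some $i\le\ell$, a path has pendant trees each lighter than $R_i$ and of total weight at least $R_i(10B)^{\ell}$. Take a shortest such subpath. Repeatedly divide it into $B$ pockets of comparable weight, and apply Claim~\ref{confluent}.

If there is no such path, then there is a pendant tree of weight at least $R_\ell$, since the graph consists of $O(g)$ paths and their pendant trees. Take a minimal one. Any pendant tree of weight at least $R_i$ contains $B$ disjoint ones of weight at least $R_{i-1}$, as otherwise it is covered by $2B$ paths with lighter pendant trees. Again apply Claim~\ref{confluent} repeatedly.
\end{proof}

Take $\ell$ to be a large multiple of $K+d$. A \e{buffer} consists of four consecutive layers of the sequence, other than the first. Write $S_0,\dots,S_4$ for its five boundaries, going inwards.

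Fix a linkage. Some buffer contains no tile of an exercised option, has no end of a tall segment on its part of $\bd(\Sg)$, and has the same number of sides with shallow nodes in all five pockets.

If this number is zero, then the buffer is an annulus of deep nodes. Otherwise, cutting along shallow root paths divides it into one or two rectangles, which we treat separately. The root path of each shallow node in a rectangle leads to one of its two ends, called the \e{top} and the \e{bottom}.

\begin{claim}\label{fit}
The linkage can be rerouted in the buffer to fit one of $h^{\poly(g,r)}$ tests. These tests depend only on the buffer, can be listed, and contain $P_\ell$.
\end{claim}
\begin{proof}[Subproof]
\e{Pushing the segments.} Add a puncture in $P_\ell$, and lift the tall segments to the universal cover of the punctured surface. Their dual tree gives a label $f(x)$ to each lifted node, with vertices on segments labelled by midpoints of edges.

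Choose a root for the tree as follows. For an annulus, take a vertex fixed by its deck transformation if there is one, and otherwise an end of the axis. For a rectangle, take the label of the boundary of $\Sg$ at the bottom.

Let $\beta(x)$ be the distance of $f(x)$ from the root, defined up to a constant if the root is an end. In an annulus, let $p$ be the change in $\beta$ around one turn. In a rectangle, let $p$ be its value at the top boundary. In both cases $|p|=O(h)$.

Fix the values at shallow nodes and on $S_0\cup S_4$. Replace $\beta$ by the least function $\hat\beta$ with these values that is integral on faces and changes by at most $1/2$ along each radial edge. If the root is a vertex, also require $\hat\beta\ge0$. Move each label towards the root accordingly.

The new labels are again compatible along radial edges. So the edges of the graph separating the two ends of a tree edge form a subgraph containing a path with the same ends as the old segment. These subgraphs are disjoint from one another and from the short segments. We will extract a linkage from them.

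At a face $x$, the value $\hat\beta(x)$ is the maximum of the \e{cones} $b(z)-\mathrm{dist}(z,x)$ over the fixed nodes $z$ in the cover, and of 0 if required. Here $b(z)=\beta(z)$, rounded up to a half-odd-integer when $z$ is a vertex.

Let $\beta_1$ be the corresponding maximum using only cones from $S_0\cup S_4$ and walks on deep nodes. Optimal walks have length $O(h)$ in a rectangle. In an annulus they can be taken simple, so they wind $O(h)$ times and have length $O(h^2)$. Confluence therefore applies to them.

Between $S_1$ and $S_3$, two sources from $S_0$ and two from $S_4$ suffice to determine $\beta_1$. Indeed, three indispensable sources on $S_0$ would each be strictly best at some node, and exchanging two of their optimal walks gives a contradiction. So there are only $h^{O(1)}$ possibilities for $\beta_1$ there, and we try them all.

\e{The cutting curve.} In a rectangle, let $\delta^-$ and $\delta^+$ be the distances, through deep nodes, to the shallow nodes at the bottom and top. Between $S_1$ and $S_3$, call a face a \e{bottom face} if $\delta^-\le r+2$. Call it a \e{top face} if $\delta^+=0$ or $\beta_1<p+r+2-\delta^+$. On all other faces there, $\hat\beta=\beta_1$.

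Consider the components of the subgraph formed by the edges between two such other faces with different values. Each belongs to a single tree edge, so we may contract it to a vertex. Its value is the average of the values on the two sides of its edges.

Choose a curve between $S_1$ and $S_3$ that passes through as few components as possible, and otherwise crosses only edges. In an annulus it is to go once around. In a rectangle it is to join a bottom face to a top face, and to meet no others. Vertices common to $S_1$ and $S_3$ may be used as extra components. There are $O(1)$ of these, and $O(1)$ components containing a doubled boundary node. We treat them as exceptions.

Apart from $O(1)$ exceptions, each component on the curve meets both $S_1$ and $S_3$, since otherwise we could go around it. The faces along either side of it then form a barrier of constant value from $S_1$ to $S_3$.

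Along the curve, the values of the components and of the intervening barriers change in steps of $1/2$. This sequence has $O(1)$ local maxima. To see this, suppose that there are five away from the exceptions. From a node of $S_2$ in each, follow an optimal walk back to a source. The value increases at full rate along this walk, so it reaches $S_1$ or $S_3$ without crossing either neighbouring component or barrier.

Three of these walks cross the same layer. Exchanging two gives walks that cross a neighbour of smaller value, and so do not increase at full rate. But their total increase is the same, and their total length, corrected for winding, is no greater. This is a contradiction.

In a rectangle, extend the curve by shortest walks to the shallow nodes at the bottom and top, and then along root paths. By the definition of a top face, $\hat\beta$ increases at all but $O(r)$ steps of the walk to the top. The other extensions have $O(r)$ nodes. Pass through an end of the first and of the last edge crossed, and erase loops.

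We now have a curve determined by $p$ and $\beta_1$. Apart from $O(r)$ exceptions, its vertices form $O(r)$ stretches in which $\hat\beta$ is strictly monotone.

\e{The test.} Contract the components on the curve, and extract the new linkage. Consecutive used vertices on the curve belong to tree edges with a common end, so their values differ by at most one. Thus the used vertices in each stretch form an interval, and the linkage crosses at all its internal vertices.

A subpath homotopic into one interval would have ends of equal value, which is impossible. So Lemma~\ref{bands} applies with $c=O(r+d)$. We include among the terminals the adhesion sets where the curves meet $\bd(\Sg)$, and any attachments of exercised options on the curves. Unused vertices on the curves are deleted.

The curves have $\poly(h,r)$ vertices, so there are $h^{\poly(g,r)}$ choices of intervals, terminals and bands. Only $O(h)$ options have deep edges on both sides of $S_4$, and only $O(r)$ others are split by it. The test also specifies which of these are exercised, and treats them as lying outside.
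\end{proof}

Choose $R=h^{\poly(g,r)}$ to exceed the number of split options plus the number of options kept over all buffers, tests and patterns. These numbers do not depend on $R$. If Claim~\ref{sequence} applies, then each test has only $h^{\poly(g,r)}$ options, and has height $\poly(h,g,r)$ after adding a hole at each curve. We solve it by trying all sets of at most $2d$ options and applying Lemma~\ref{solve}.

Some option in $P_\ell$ is then redundant. Remove it and repeat. When Claim~\ref{sequence} no longer applies, try all sets of at most $2d$ remaining options.
\end{proof}

It remains to bound the height. We need two more known results.
\begin{itemize}
\item There is $W=2^{O(K+g)}$ such that, for $K$ paths in a surface of Euler genus $g$, a vertex inside $W$ concentric contractible cycles enclosing no terminal can be deleted without affecting the existence of a linkage~\cite{mazoit}.
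\item Suppose that a plane graph of treewidth at most $w$ has $Cw^2$ concentric cycles, for a suitable constant $C$, with every terminal inside the first or outside the last. Then an edge whose deletion preserves the table can be found in polynomial time~\cite{wz}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{options}]
Give each terminal of $G_0$ its own hole, as before. Regular neighbourhoods of the components of the sets $\Sg_j$ are nested or disjoint. Along a nested sequence, the Euler characteristic is monotone and changes $O(g)$ times. Where it is constant, the difference of two members is a union of $O(g)$ annuli, each containing a concentric cycle at every intervening level.

Suppose that such an annulus lies above level $r$, spans more than a large multiple of $W^2$ levels, and contains no option. If its treewidth is $O(W)$, delete an edge using~\cite{wz}. Otherwise, the planar grid theorem~\cite{rst} gives a vertex inside $W$ contractible cycles. This vertex can be deleted, by~\cite{mazoit} applied to the tall segments.

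After these deletions, a component of $\Sg_j$ with $j>r$ and at most $R$ options has height at most $j+O((R+g)W^2)$.

Let $R=2^{\poly(g,r)}$ be sufficiently large, and let $M$ be a large multiple of $(g+d)W^2$. Choose $j$ greatest such that a component $\Gamma$ of $\Sg_j$ contains more than $R$ options. If there is none, or if $j\le r+M$, then the height is $2^{\poly(g,r)}$ and Lemma~\ref{bounded} applies.

Otherwise, divide the $M$ levels below $\Gamma$ into \e{buffers}, each a large multiple of $W^2$ levels wide. For any linkage, some buffer consists of annuli containing no exercised option. Let $\mathcal C$ be their concentric cycles. Reroute the tall segments to use as few edges outside $\mathcal C$ as possible.

In each annulus, the union of the linkage and $\mathcal C$ has treewidth $O(W)$, by~\cite{mazoit,rst}. So it has a separating closed curve with $O(W)$ vertices near each end. By minimality, a subpath returning to the same curve meets only $O(W)$ further cycles.

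Hence, in the middle third of the annulus, the linkage consists of $p=O(W)$ crossing paths. No two consecutive ones are joined outside by a subpath homotopic into the annulus, since a cycle would give a shortcut.

Let $p^*$ be the greatest number of disjoint paths of $G_0$ across the middle third. If $p=p^*$, then the linkage crosses a fixed minimum separator once at each vertex.

If $p<p^*$, fix $p+1$ crossing paths orthogonal to the cycles. By Menger's theorem, $O(p)$ cycles at each end allow us to transfer the linkage to the first $p$ of these paths. This may rotate the pairing. The spare path and $p+1$ cycles allow a rotation by one position, so $O(p^2)$ cycles restore the pairing. The linkage now crosses a fixed curve exactly on the $p$ chosen paths.

In either case, Lemma~\ref{bands} shows that the linkage fits one of $W^{\poly(g,r)}$ tests, all containing $\Gamma$. This number does not depend on $R$. By the choice of $j$, each test has height $2^{\poly(g,r)}$ after adding a hole at each cutting curve. So Lemma~\ref{bounded} computes its table. Withdrawing options one at a time gives a smallest set for each entry.

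For suitable $R$, some option in $\Gamma$ is never kept, and so is redundant. Remove it and repeat. There are at most $n$ rounds, which proves the theorem.
\end{proof}

\end{document}
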